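\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm,amsfonts,amsmath}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Dir}{\mathfrak D}
\newcommand{\cH}{\mathcal H}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\dv}{\operatorname{div}}

\title[H. L. for general KCLG]{Hydrodynamic Limit for General\\ Kinetically Constrained Lattice Gases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider {\sl kinetically constrained lattice gases} (KCLG): exclusion processes, reversible for the Bernoulli measures, in which a jump is forbidden unless an increasing local constraint holds. Every dimension and every finite range constraint are allowed. The model may thus be cooperative and non gradient, and it may have an ergodicity breaking transition. No unconstrained jumps are added. We start from a product measure whose H\"older profile stays above a threshold $\rho_*$, defined by a finite volume ergodicity condition, and prove that the density follows the nonlinear diffusion equation with the Green--Kubo matrix. The threshold is smaller than one for every model which is ergodic at some density, and in dimension one it is exactly the ergodicity threshold. Since blocked structures may cost a negligible amount of entropy, the usual methods do not apply. We show that these structures are never formed, by means of a regularity theory for the local relative entropy.
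\end{abstract}

\maketitle

\section{Introduction}

In this article we derive the \textbf{nonlinear diffusion equation}
\begin{equation}\label{pde}
\begin{cases}
\partial_t\rho=\nabla\cdot\big(D(\rho)\nabla\rho\big)\\
\rho(0,\cdot)=\rho_0(\cdot)
\end{cases}
\end{equation}
as the macroscopic law of a general {\sl kinetically constrained lattice gas} (KCLG). These are exclusion processes in which a jump is possible only when enough facilitating sites are present nearby. They are standard models of glassy dynamics \cite{HT}. As in \cite{GLT}, we let particles facilitate the motion. The convention of the physics literature is recovered by exchanging particles and holes.

For rates bounded away from zero, \eqref{pde} follows from the non gradient method of Varadhan and Quastel \cite{V,Q,FUY}; see \cite{FGW} for a quantitative version. The first result for a KCLG is due to Gon\c calves, Landim and Toninelli \cite{GLT}, and vanishing profiles were later considered in \cite{BCSS}. The models in these papers are gradient and {\sl non cooperative}: a finite cluster of particles can travel everywhere and unlock any jump. The models of main physical interest have neither property, and some of them lose ergodicity at a non trivial density, a possibility already pointed out in \cite{GLT}. For the Kob--Andersen model, Shapira \cite{S1} obtained \eqref{pde} after allowing the forbidden jumps at a slowly vanishing rate; see also \cite{S2}. He recently classified the one dimensional KCLG, one of whose three classes has an ergodicity breaking transition \cite{S3}. We know of no published hydrodynamic limit for a cooperative KCLG with its hard constraints; see \cite[Problem 8.1]{HT}.

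The obstruction is the following. In the planar Kob--Andersen model an empty double line is frozen forever. A grid of such lines with a slowly diverging mesh stops all transport, and it costs an entropy $o(N^2)$ on a torus of side $N$. Hence the superexponential estimates of the Entropy method are false, and so is the statement that the Relative Entropy method would prove. One has to show that obstacles of negligible entropy, absent at time zero, are not created later.

Here we do this for every finite range increasing constraint, in every dimension. The only assumption is static and involves no rate of convergence: at the densities considered, two holes in a large box can typically be interchanged by allowed moves inside a box twice as large. We prove that this holds at high density for every KCLG which is ergodic at some density. In dimension one it holds in the whole open ergodic phase, and for the Kob--Andersen models it holds at all densities. We do not treat profiles which enter the non ergodic phase, and for $d\ge2$ we do not know whether our condition always holds down to the ergodicity threshold.

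The proof goes by contradiction. If an atypical window of side $N^\gamma$ ever appears, we condition on the time and place of the first one, at a logarithmic entropy cost. Up to that time the constraints are harmless. We then show that the relative entropy per site around this point decays geometrically from one scale to the next. At the last scale too little entropy is left to pay for the atypical window.

The iteration is modelled on the large scale regularity theory of Avellaneda and Lin \cite{AL}. It uses a Caccioppoli inequality for the entropy, related to the local entropy bounds of Fritz \cite{F} and to the $L^2$ inequalities of \cite{GGM,FGW}. We also need a degenerate version of Varadhan's theorem on closed forms. The constraints enter only through allowed paths of small congestion, in the spirit of the multistep moves of \cite{MST}, which we construct by renormalization.

The article is organized as follows. Section \ref{results} contains the definitions and the main theorems. In section \ref{local} we prove the hydrodynamic limit from three estimates. The Caccioppoli inequality is proved in section \ref{cacc}, and the other two in section \ref{repl}. Section \ref{paths} is devoted to the paths and to the threshold $\rho_*$.

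\section{Statement of results}\label{results}

Let $|\cdot|$ be the sup norm, $\Lambda_n=\{x\in\Z^d:|x|\le n\}$, and $\T^d_N=(\Z/N\Z)^d$. A configuration $\eta$ has $\eta(x)=1$ if $x$ is occupied and $\eta(x)=0$ if $x$ is a \textbf{hole}. We write $\tau_x$ for the translations, $\eta^{x,y}$ for the configuration with the values at $x$ and $y$ exchanged, and $\nabla_{x,y}f(\eta)=f(\eta^{x,y})-f(\eta)$.

A \textbf{KCLG} is given by an integer $r\ge1$ and functions $c_1,\dots,c_d\ge0$ such that $c_j$ depends only on the sites of $\Lambda_r\setminus\{0,e_j\}$ and the event $\{c_j>0\}$ is non empty and increasing. For a bond $b=\{x,x+e_j\}$ put $c_b=\tau_xc_j$ and $b^+=x+\Lambda_r$. The process $\eta_t$ on $\{0,1\}^{\T_N^d}$ has generator
\[
\mathcal Lf=\sum_b c_b\,\nabla_bf .
\]
The Bernoulli product measures $\nu_\alpha$ are reversible.

\begin{definition}
A finite sequence of bonds of $\Lambda$ is \textbf{legal in $\Lambda$} for $\eta$ if, performing the exchanges in order from $\eta1_\Lambda$, each one has positive rate when its turn comes. Exchanges of equal values are permitted. Two holes $x,y$ are \textbf{linked in $\Lambda$} if the transposition $(x\,y)$ is the product of a legal sequence.
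\end{definition}

We use three facts without further mention. A legal sequence stays legal if $\eta$ or $\Lambda$ is increased. Being linked is an equivalence relation. If a legal sequence carries two holes to two linked holes, they were linked, by conjugation. Consider the condition
\begin{equation}\label{E}
\limsup_{n\to\infty}\ \nu_\rho\big(\text{any two holes of $\Lambda_n$ are linked in $\Lambda_{2n}$}\big)=1 .
\end{equation}
The event is increasing. Let $\rho_*$ be the infimum of the $\rho\in(0,1)$ satisfying \eqref{E}. The model is \textbf{ergodic} at $\rho$ if, $\nu_\rho$-almost surely on $\Z^d$, every $\eta^b$ can be reached from $\eta$ by finitely many exchanges of positive rate. Let $\rho_c$ be the infimum of such $\rho\in(0,1)$. In both cases $\inf\emptyset=1$.

Let $\chi(\rho)=\rho(1-\rho)$. The \textbf{diffusion matrix} is the symmetric matrix given by the variational form of the Green--Kubo formula,
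\begin{equation}\label{GK}
a\cdot D(\rho)a=\frac1{2\chi(\rho)}\inf_F\sum_{j=1}^dE_{\nu_\rho}\Big[c_j\Big(a_j\big(\eta(0)-\eta(e_j)\big)+\sum_x\nabla_{0,e_j}\tau_xF\Big)^2\Big],
\end{equation}
where $F$ runs over local functions.

\begin{definition}
A \textbf{weak solution} of \eqref{pde} is a function $\rho\in L^2([0,T],H^1(\T^d))$, with values in a compact subset of $(\rho_*,1)$, such that for every smooth $G$ vanishing at time $T$,
\[
\int_0^T\!\!\int_{\T^d}\big(\rho\,\partial_tG-\nabla G\cdot D(\rho)\nabla\rho\big)\,du\,dt+\int_{\T^d}\rho_0\,G(0,\cdot)\,du=0 .
\]
\end{definition}

Let $\mathbb P$ be the law of the process started from the product measure with marginals $\rho_0(x/N)$, and let $\eta^\ell(x)$ be the average of $\eta$ over $x+\Lambda_\ell$.

\begin{theorem}\label{main}
For every KCLG, $D$ is continuous and positive definite on $(\rho_*,1)$. If $\rho_0:\T^d\to(\rho_*,1)$ is H\"older continuous, then \eqref{pde} has a unique weak solution $\rho$. For every sufficiently small $\gamma>0$, with $\ell=\lfloor N^\gamma\rfloor$, and all $T,\epsilon,a>0$,
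\[
\lim_{N\to\infty}N^a\,\mathbb P\Big[\sup_{t\le T}\ \max_{x\in\T_N^d}\big|\eta^\ell_{tN^2}(x)-\rho(t,x/N)\big|>\epsilon\Big]=0 .
\]
In particular $N^{-d}\sum_x\eta_{tN^2}(x)\delta_{x/N}$ converges in probability to $\rho(t,u)\,du$.
\end{theorem}

Our second result locates $\rho_*$. An \textbf{oriented rule} consists of a neighbor $e$ of the origin and a set $U\subset\Lambda_{2r}\setminus\{0,e\}$ such that $c_{\{0,e\}}>0$ whenever $U$ is occupied, and such that $U\cup\{e\}$ lies in an open half space $\{z:u\cdot z>0\}$.

\begin{theorem}\label{threshold}
\begin{enumerate}
\item[(a)] For every KCLG, $\rho_c\le\rho_*$, and the following are equivalent: $\rho_c<1$; $\rho_*<1$; there is an oriented rule.
\item[(b)] If $d=1$, then $\rho_*=\rho_c$.
\item[(c)] Consider the Kob--Andersen model with parameter $2\le k\le d$, in which $c_b$ is the indicator that each endpoint of $b$ has at least $k-1$ occupied neighbors outside $b$. Then $\rho_*=0$.
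\end{enumerate}
\end{theorem}

We give two examples with a transition. In $d=1$, keep only one term of the rate of \cite{GLT}, namely $c_1=\eta(2)$. Then $\rho_c=1/2$ by \cite{S3}, and Theorem \ref{main} applies to all H\"older profiles with values in $(1/2,1)$. In $d=2$, consider the North-East lattice gas: the exchange at $b$ requires the north and east neighbors of both endpoints, outside $b$, to be occupied. Infinite oriented paths of holes are frozen and there is an oriented rule, so $0<\rho_c\le\rho_*<1$.

\section{The Local Entropy Method}\label{local}

In this section we prove Theorem \ref{main}, except for the assertions on $D$, which are proved in section \ref{repl}. Fix a compact interval $I\subset(\rho_*,1)$ containing the range of $\rho_0$ in its interior. Constants $C,c$ may depend on the rates, $I$, $\rho_0$, $T$ and $a$.

\subsection{Three estimates}
For a probability $\mu$ on $\{0,1\}^B$ and $b^+\subset B$, set
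\[
\Dir_b(\mu)=\sum_\eta c_b(\eta)\big(\sqrt{\mu(\eta^b)}-\sqrt{\mu(\eta)}\big)^2,\qquad \Dir(\mu)=\sum_{b^+\subset B}\Dir_b(\mu).
\]
We denote by $\mu_B$ the marginal of $\mu$ on $B$, and by $H(\mu_B|\alpha)$ its entropy relative to the product measure with density $\alpha$, which may depend on the site. Both $H(\mu_B|\alpha)$ and $\Dir_b(\mu_B)$ increase with $B$. For densities in $I$, the entropy inequality \cite[Appendix 1]{KL} and Hoeffding's inequality give
\begin{align}
H(\mu_B|\alpha')&\le2H(\mu_B|\alpha)+C\sum_{x\in B}\big(\alpha(x)-\alpha'(x)\big)^2,\label{change}\\
E_\mu\Big[\Big(\sum_xg(x)\tau_x\psi\Big)^2\Big]&\le C_\psi\big(1+H(\mu_B|\alpha)\big)\sum_xg(x)^2,\label{linear}\\
E_\mu\sum_{x\in\T_N^d}\big(\eta^\ell(x)-\alpha^\ell(x)\big)^2&\le CH(\mu|\alpha)+C(N/\ell)^d.\label{square}
\end{align}
In \eqref{linear}, $\alpha$ is constant, $\psi$ is local and centered under $\nu_\alpha$, and the sum depends only on the sites of $B$.

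In section \ref{repl} we define, for large $\ell$, what it means for a site $x$ to be \textbf{regular}. This event depends only on $x+\Lambda_{2\ell}$, and
\begin{equation}\label{rare}
\nu_\alpha(x\text{ is not regular})\le e^{-(\log\ell)^3},\qquad\alpha\in I .
\end{equation}
A configuration on the torus is regular if every site $x$ is regular and has $\eta^\ell(x)\in I$. In the next two lemmas $\mu$ is concentrated on regular configurations, $\Lambda^+$ is the $3\ell$-neighborhood of $\Lambda$, and $\bar\eta(B)$ is the average of $\eta$ over $B$.

\begin{lemma}[Logarithmic Sobolev inequality]\label{lsi}
Let $\Lambda$ be a disjoint union of boxes $B$ with sides in $[L,2L]$, where $\ell^2\le L\le N/4$. Let $\alpha$ take a constant value $\alpha_B\in I$ on each of them. Then
\[
H(\mu_\Lambda|\alpha)\le CL^2\Dir(\mu_{\Lambda^+})+C\sum_B\Big(|B|\,E_\mu\big[(\bar\eta(B)-\alpha_B)^2\big]+\log N\Big).
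\]
\end{lemma}

For $\phi:\T_N^d\to\R^d$ put
\[
U^\phi=\sum_{x,j}\phi_j(x)\big(\eta(x)-\eta(x+e_j)\big),\qquad W^\phi=\sum_{x,j}\phi_j(x)\,\tau_xc_j\,\big(\eta(x)-\eta(x+e_j)\big).
\]

\begin{lemma}[Replacement Lemma]\label{replacement}
For $\alpha\in I$ and $\delta>0$ there are a local function $F$ with values in $\R^d$ and a continuous function $\mathfrak e:I\to\R_+$, with $\mathfrak e(\alpha)<\delta^2$, such that the following holds. Let $\ell^2\le L\le N$. Let $\phi$ be supported in a cube $\Lambda$ of side at most $3L$, bounded by $A$ and $(A/L)$-Lipschitz. Put $V^\phi=W^\phi-U^{D(\alpha)\phi}+\mathcal L\sum_x\phi(x)\cdot\tau_xF$. Then
\begin{align}
\big(E_\mu V^\phi\big)^2&\le\Big(E_\mu\sum_x|\phi(x)|^2\,\mathfrak e(\eta^\ell(x))+o(L^d)\Big)\Dir(\mu_{\Lambda^+}),\label{rep1}\\
\big(E_\mu U^\phi\big)^2&\le\Big(C\sum_x|\phi(x)|^2+o(L^d)\Big)\Dir(\mu_{\Lambda^+}),\label{rep2}
\end{align}
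as $\ell\to\infty$, uniformly for fixed $\alpha,\delta,A$.
\end{lemma}

The third estimate concerns a conditioned law $\mathbb Q=\mathbb P(\cdot\,|\mathcal A)$, where $\mathcal A$ is any event of trajectories with $\mathbb P(\mathcal A)\ge e^{-h}$ and $h\ge1$. Let $\mu_t$ be the law of $\eta_t$ under $\mathbb Q$. We identify $\Lambda_n$ with its image in the torus and define the \textbf{local entropy}
\[
\cH_L(t,\alpha)=\frac1L\sum_{n\ge0}e^{-n/L}H(\mu_{t,\Lambda_n}|\alpha).
\]
By monotonicity, $H(\mu_{t,\Lambda_n}|\alpha)\le Ce^{n/L}\cH_L(t,\alpha)$.

\begin{lemma}[Caccioppoli inequality]\label{caccioppoli}
For $L\ge C$, $\alpha\in I$ and $0\le s\le t\le s+2L^2$,
\[
\cH_L(t,\alpha)+\int_s^t\Dir(\mu_{t',\Lambda_{2L}})\,dt'\le C\big(\cH_L(s,\alpha)+h\big).
\]
\end{lemma}

We shall also use Dynkin's formula under $\mathbb Q$. Suppose that $\nabla_b\Theta_t$ vanishes except for $O(L^d)$ bonds and is $O(1/L)$. Let $M$ be the increment of the Dynkin martingale of $\Theta$ over a time $O(L^2)$. Then $E_{\mathbb P}\,e^{\lambda M}\le e^{O(\lambda^2L^d)}$ for $|\lambda|\le1$, so Jensen's inequality gives
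\begin{equation}\label{dynkin}
E_{\mathbb Q}M=O\big(\sqrt{hL^d}\big)\qquad\text{if }h\le L^d .
\end{equation}

\subsection{The hydrodynamic equation}
The De Giorgi--Nash estimates \cite[Ch.~III, \S10]{LSU} and Schauder's fixed point theorem give a weak solution $\rho$ with values in the range of $\rho_0$. For some $\beta\in(0,1]$ it satisfies
\begin{equation}\label{holder}
|\rho(t,u)-\rho(t',u')|\le C\big(|u-u'|+|t-t'|^{1/2}\big)^\beta .
\end{equation}

Uniqueness follows by doubling the space variable. Let $v,v'$ be two solutions and $w(t,u,u')=v(t,u)-v'(t,u')$. Let $\psi=\psi(u-u')\ge0$ be smooth, and let $\Phi$ be a smooth convex approximation of the absolute value with $\Phi''=0$ outside $[-\delta,\delta]$. Test
\[
\partial_tw=\nabla_u\cdot(D(v)\nabla v)-\nabla_{u'}\cdot(D(v')\nabla v')
\]
with $\Phi'(w)\psi$. This shows that the space-time integral of $\Phi''(w)(|\nabla v|^2+|\nabla v'|^2)\psi$ is bounded uniformly in $\delta$. The right hand side also equals $(\nabla_u+\nabla_{u'})\cdot(D(v)\nabla v-D(v')\nabla v')$, and $(\nabla_u+\nabla_{u'})\psi=0$. Therefore
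\begin{align*}
\frac d{dt}\iint\Phi(w)\psi&=-\iint\Phi''(w)\,(\nabla v-\nabla v')\cdot\big(D(v)\nabla v-D(v')\nabla v'\big)\psi\\
&\le C\omega(\delta)^2\iint\Phi''(w)|\nabla v'|^2\psi,
\end{align*}
where $\omega$ is the modulus of continuity of $D$. Let $\delta\to0$, and then let $\psi$ tend to a Dirac mass. We obtain $v=v'$.

\subsection{Conditioning on the first defect}
Put $c_0=\beta/(d+2)$ and let $\gamma\le c_0/(3d+3)$. We use four small constants $\theta,\delta,\epsilon,\kappa$, chosen in this order. The first two are fixed in Lemma \ref{decay}. By compactness, finitely many of the sets $\{\mathfrak e<\delta^2\}$ of Lemma \ref{replacement} cover $I$. It suffices to prove the theorem for small $\epsilon$. We may thus assume that every subinterval of $I$ of length $4\epsilon$ lies in one of these sets, and that $I$ contains the $2\epsilon$-neighborhood of the range of $\rho_0$.

Call $x$ \textbf{bad} at time $t$ if it is not regular or if $|\eta_t^\ell(x)-\rho(t/N^2,x/N)|\ge\epsilon$. Let $\mathfrak t$ be the first time at which there is a bad site. Suppose, for a contradiction, that $\mathbb P(\mathfrak t\le TN^2)\ge N^{-a-1}$ along a subsequence.

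With conditional probability at least $c$, no jump occurs in $(\mathfrak t,\mathfrak t+N^{-d}]$. Hence there are a time $t_*$ and a site, which we take as the origin, such that the event
\[
\big\{t_*-N^{-d}<\mathfrak t\le t_*,\quad 0\text{ is bad at time }\mathfrak t,\quad \eta_{t_*}=\eta_{\mathfrak t}\big\}
\]
has probability at least $N^{-C}$. Define
\[
L_0=\min\big(\kappa N,\sqrt{t_*/2}\big),\qquad L_j=\theta^jL_0,\qquad\alpha_0=\rho(t_*/N^2,0).
\]
If $L_0\ge N^{c_0}$, let $j_*$ be the last index with $L_j\ge\ell^3$. For $1\le j\le j_*$ let $\alpha_j$ be the density in $\Lambda_{L_j}$ at time $t_*-L_j^2$. These are $O(\log N)$ variables, each taking at most $N^d+1$ values. We fix their most likely joint value on the above event.

In all cases we obtain an event $\mathcal A$ with $\mathbb P(\mathcal A)\ge e^{-h}$, where $h=C_\theta\log^2N$. Under $\mathbb Q=\mathbb P(\cdot\,|\mathcal A)$ the configuration is regular up to time $t_*-1$, and the $\alpha_j\in I$ are deterministic. By \eqref{change} and \eqref{holder},
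\begin{equation}\label{initial}
\cH_L(0,\alpha_0)\le CL^d(L/N)^{2\beta}+Ch\qquad\text{if }t_*\le2L^2 .
\end{equation}
The \textbf{excess} at scale $L_j$ is $E_j=L_j^{-d}\,\cH_{L_j}(t_*-L_j^2,\alpha_j)$.

\subsection{The macroscopic scale}

\begin{lemma}\label{top}
Suppose that $L_0\ge N^{c_0}$. After passing to a subsequence and shrinking $\mathcal A$, with $h$ still of order $\log^2N$, we have $E_0\le C\kappa^{2\beta}+o(1)$.
\end{lemma}

\begin{proof}
If $t_*=2L_0^2$, use \eqref{initial} and Lemma \ref{caccioppoli}. Otherwise $L_0=\kappa N$, and we may assume that $t_*/N^2\to T_*\ge2\kappa^2$. We work up to the macroscopic time $T_*-\kappa^2/2$.

The empirical measure is tight under $\mathbb Q$, with continuous limit paths. Indeed, for the stationary process, an increment of $\sum_xG(x/N)\eta_t(x)$ is half the difference of a forward and a backward martingale increment. So an oscillation larger than $sN^d$ within a time $\varsigma N^2$ has probability at most $C\varsigma^{-1}e^{-c_Gs^2N^d/\varsigma}$, while $\mathbb Q$ has density at most $e^{CN^d}$ with respect to the stationary law. Choose a path $v(t,u)\,du$ in the support of a limit point. Intersect $\mathcal A$ with neighborhoods of this path which shrink so slowly that their $\mathbb Q$-probability is at least $1/N$. Now the empirical measure converges to $v$ on $\mathcal A$, uniformly in time. Moreover $v$ takes values in $I$ and $v(0,\cdot)=\rho_0$.

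By Lemma \ref{caccioppoli} with $L=N$, $\int\Dir(\mu_t)\,dt\le CN^d$. Thus the measures giving mass $N^{-d}\Dir_b(\mu_t)\,dt$ to the point $(t/N^2,b/N)$ converge, along a subsequence, to a finite measure $\mathfrak m$. Partition the torus into boxes with sides in $[\varsigma N,2\varsigma N]$, and let $v^\varsigma_t$ be the average of $v(t/N^2,\cdot)$ on each box. Lemma \ref{lsi} gives
\begin{equation}\label{nohidden}
N^{-d-2}\int H(\mu_t|v_t^\varsigma)\,dt\le C\varsigma^2+o(1).
\end{equation}
By \eqref{square}, letting $\varsigma\to0$, we see that $\eta^\ell$ converges to $v$ in mean square over space, time and $\mathbb Q$.

Let $\phi$ be a smooth macroscopic vector field, evaluated at $(t/N^2,x/N)$. The quantity $N^{-d-1}\int E_{\mathbb Q}U^\phi dt$ converges to $\iint v\,\nabla\cdot\phi$, so \eqref{rep2} shows that $\nabla v\in L^2$. By Schwarz inequality, $N^{-d-1}|\int E_{\mathbb Q}W^\phi dt|\le C\|\phi\|_2+o(1)$. Along a subsequence this functional therefore converges to $\iint\phi\cdot\mathfrak j$ for some $\mathfrak j\in L^2$. By \eqref{dynkin}, $\partial_tv+\nabla\cdot\mathfrak j=0$, and the last term of $V^\phi$ does not contribute in the limit. Hence, if $\phi$ is supported in a closed space-time cube $S$, \eqref{rep1} yields
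\[
\Big(\iint\phi\cdot\big(\mathfrak j+D(\alpha)\nabla v\big)\Big)^2\le\mathfrak m(S)\iint|\phi|^2\,\mathfrak e(v).
\]
By Lebesgue differentiation, $|\mathfrak j+D(\alpha)\nabla v|^2\le C\,\mathfrak e(v)\,\mathfrak m'$ almost everywhere, where $\mathfrak m'$ is the density of the absolutely continuous part of $\mathfrak m$. For each integer $n$, apply this to finitely many $\alpha$ whose sets $\{\mathfrak e<1/n\}\cap(\alpha-1/n,\alpha+1/n)$ cover $I$. We get $\mathfrak j=-D(v)\nabla v$, so $v=\rho$ by uniqueness.

Finally, let $\varsigma\to0$ slowly in \eqref{nohidden}. There is $s\in[t_*-2L_0^2,t_*-L_0^2]$ with $H(\mu_s|v_s^\varsigma)=o(N^d)$. By \eqref{change} and \eqref{holder}, $\cH_{L_0}(s,\alpha_0)\le C\kappa^{2\beta}L_0^d+o(N^d)$. Lemma \ref{caccioppoli} concludes the proof.
\end{proof}

\subsection{Decay of the excess}
Below, $C$ does not depend on $\theta,\delta$, while $C'$ may.

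\begin{lemma}\label{decay}
There are $\theta,\delta>0$ such that, for $\epsilon$ as above, $\kappa$ small, $N$ large and $j<j_*$,
\[
E_{j+1}\le\theta E_j+C'hL_j^{-d},\qquad(\alpha_{j+1}-\alpha_j)^2\le C\theta^{-d}\big(E_j+hL_j^{-d}\big).
\]
\end{lemma}

\begin{proof}
Write $L=L_j$, $\alpha=\alpha_j$, $\alpha'=\alpha_{j+1}$ and $\bar E=E_j+hL^{-d}$. By Lemma \ref{caccioppoli}, on the time interval $[t_*-L^2,t_*]$,
\begin{equation}\label{apriori}
H(\mu_{t,\Lambda_n}|\alpha)\le Ce^{n/L}L^d\bar E,\qquad\int\Dir(\mu_{t,\Lambda_{2L}})\,dt\le CL^d\bar E .
\end{equation}
With \eqref{linear}, this gives the second assertion.

For small $\kappa$, \eqref{holder} shows that $|\eta^\ell_t(x)-\alpha_0|\le2\epsilon$ when $|x|\le2L$ and $t\in[t_*-L^2,t_*-1]$. So one member of our finite cover has $\mathfrak e(\eta_t^\ell(x))<\delta^2$ in this whole cylinder. Let $\mathsf D$ be its matrix and $F$ its local function. Subtracting a constant, we center $F$ under $\nu_\alpha$.

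\smallskip
\emph{Step 1: an approximate heat equation.} Put $\pi_t(g)=L^{-d}\sum_xg(x/L)(\eta_{t_*+tL^2}(x)-\alpha)$. Let $\sigma\in[-1/16,-L^{-2}]$, and let $G(t,u)$ be smooth for $t\le\sigma$ and supported in $\{t>-1,|u|<1\}$. Set
\[
X_G=\pi_\sigma(G_\sigma)-\int_{-1}^\sigma\pi_t\big(\partial_tG+\nabla\cdot\mathsf D\nabla G\big)\,dt .
\]
We claim that
\begin{equation}\label{weak}
E_{\mathbb Q}X_G^2\le C_G\big(\delta^2+o(1)\big)\bar E+C'_G\,hL^{-d},
\end{equation}
where the dependence on $G$ is through its $C^4$ norm.

We first bound the mean of $X_G$. Read $G$ in microscopic variables, let $\phi_i(x)=L(G(x+e_i)-G(x))$, and apply Dynkin's formula to
\[
\Theta=\sum_xG(x)(\eta(x)-\alpha)+L^{-1}\sum_x\phi(x)\cdot\tau_xF .
\]
We have $\mathcal L\Theta=L^{-1}(V^\phi+U^{\mathsf D\phi})$. Divide the formula by $L^d$. After a summation by parts, $U^{\mathsf D\phi}$ produces the term $\nabla\cdot\mathsf D\nabla G$. The discretization error and the remaining terms containing $F$ are sums as in \eqref{linear} with an extra factor $1/L$, and contribute $o(1)\bar E^{1/2}$. By \eqref{rep1} and \eqref{apriori}, $V^\phi$ contributes at most $C_G(\delta+o(1))\bar E^{1/2}$. The martingale is controlled by \eqref{dynkin}. So $(E_{\mathbb Q}X_G)^2$ obeys the bound in \eqref{weak}. This remains true when $h>L^d$, because $X_G$ is bounded.

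The same argument applies to the conditioning on any subset of $\mathcal A$, with its own cost and its own excess. Split $\mathcal A$ into $O(N^d)$ pieces on which $X_G$ varies by at most $N^{-d}$. Averaged over the pieces, the cost and each relative entropy exceed those of $\mathbb Q$ by at most the logarithm of the number of pieces. Averaging the bounds on the squared means proves \eqref{weak}.

\smallskip
\emph{Step 2: block densities.} Put $\varrho=\theta^{1-1/(2d+4)}$, so that $\varrho^{d+2}=\theta^{d+3/2}$. Let $B\subset\Lambda_{\varrho L}$ be a box with sides at least $\theta^{d+2}L$, and let $s=t_*+\sigma L^2$ with $-\varrho^2\le\sigma\le-\theta^2$. Choose a smooth probability density $g$, supported in $\{|u|\le2\varrho\}$ and with derivatives bounded in terms of $\theta$, such that
\[
L^{-d}\sum_x\big(g(x/L)-L^d1_B(x)/|B|\big)^2\le\varrho^2 .
\]
By \eqref{linear} and \eqref{apriori}, $E_{\mathbb Q}\big[(\bar\eta_s(B)-\alpha-\pi_\sigma(g))^2\big]\le C\varrho^2\bar E$.

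Let $P_t$ be the semigroup of $\nabla\cdot\mathsf D\nabla$ on $\R^d$. Fix a smooth cutoff $\zeta$, supported in $\{t>-1,|u|<1\}$ and equal to one on $\{t\ge-1/2,|u|\le1/2\}$. Take $G=\zeta P_{\sigma-t}g$. Then $\mathcal R=\partial_tG+\nabla\cdot\mathsf D\nabla G$, extended by zero for $t>\sigma$, is supported where $\zeta$ is not locally constant. There the heat kernel and its gradient are Lipschitz functions of the space-time position of the pole. So the functions $\mathcal R$ attached to two pairs $(B,s)$ differ by at most $C\varrho$.

One admissible pair is $(\Lambda_{\theta L},t_*-\theta^2L^2)$, whose density is $\alpha'$. We subtract the two expressions $X_G$ and use \eqref{linear}, \eqref{apriori} and \eqref{weak}. If $\delta$ is small in terms of $\theta$, we get
\begin{equation}\label{blocks}
E_{\mathbb Q}\big[(\bar\eta_s(B)-\alpha')^2\big]\le C\varrho^2\bar E+C'hL^{-d}.
\end{equation}

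\smallskip
\emph{Step 3: back to the entropy.} By \eqref{apriori} there is $s\in[t_*-2\theta^2L^2,t_*-\theta^2L^2]$ with $\Dir(\mu_{s,\Lambda_{2L}})\le C\theta^{-2}L^{d-2}\bar E$. Partition $\Lambda_{\varrho L}$ into boxes with sides in $[\theta^{d+2}L,2\theta^{d+2}L]$. Lemma \ref{lsi} and \eqref{blocks} give
\[
H(\mu_{s,\Lambda_{\varrho L}}|\alpha')\le C\big(\theta^{2d+2}+\varrho^{d+2}\big)L^d\bar E+C'h .
\]
By \eqref{change}, \eqref{apriori} and the second assertion of the lemma, the terms $n>\varrho L$ contribute at most $Ce^{-\varrho/2\theta}L^d\bar E$ to $\cH_{\theta L}(s,\alpha')$. Hence $\cH_{\theta L}(s,\alpha')\le C\theta^{d+3/2}L^d\bar E+C'h$. Lemma \ref{caccioppoli} now gives $E_{j+1}\le C\theta^{3/2}\bar E+C'hL^{-d}$, and we fix $\theta$ so small that $C\theta^{1/2}\le1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Suppose first that $L_0\ge N^{c_0}$. Lemma \ref{decay} gives $E_j\le\theta^jE_0+C'hL_j^{-d}$. By Lemma \ref{top}, for small $\kappa$ and large $N$,
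\[
|\alpha_{j_*}-\alpha_0|\le C'\kappa^\beta+o(1)\le\epsilon/2 .
\]
By the choice of $\gamma$, $\theta^{j_*}L_{j_*}^d=L_{j_*}^{d+1}/L_0\le C'$. So Lemma \ref{caccioppoli} gives, with $\alpha=\alpha_{j_*}$,
\begin{equation}\label{end}
H(\mu_{t_*,\Lambda_{2\ell}}|\alpha)\le C'\log^2N .
\end{equation}
If $L_0<N^{c_0}$, then \eqref{end} holds with $\alpha=\alpha_0$, by \eqref{initial} and Lemma \ref{caccioppoli} with $L=N^{c_0}$.

But $\mu_{t_*,\Lambda_{2\ell}}$ is concentrated on the event that $0$ is not regular or $|\eta^\ell(0)-\alpha|\ge\epsilon/3$. By \eqref{rare}, this event has $\nu_\alpha$-probability at most $2e^{-(\log\ell)^3}$. Hence the entropy in \eqref{end} is at least $(\log\ell)^3-1$, a contradiction. \qed

\section{The Caccioppoli Inequality}\label{cacc}

We prove Lemma \ref{caccioppoli}. Let $q_t(\eta,b)\,dt$ be the $\mathbb Q$-expected number of jumps from $\eta$ across $b$ during $dt$, and let $m_t(\eta,b)=\mu_t(\eta)c_b(\eta)$. When $\eta^b=\eta$ we put $q_t=m_t$. Let
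\begin{equation}\label{young}
\Psi(q,m)=\sup_{z\in\R}\big\{qz-m(e^z-1)\big\},\qquad a_t=\sum_{\eta,b}\Psi(q_t,m_t).
\end{equation}
For a bounded function $z(t,\eta,b)$, the variable $\exp\{\sum_{\rm jumps}z-\int\sum_bc_b(e^z-1)\,dt\}$ has $\mathbb P$-mean one. By Jensen's inequality its exponent has $\mathbb Q$-mean at most $h$. Optimizing over $z$ gives $\int a_t\,dt\le h$. We may assume that $\mu_t>0$: mix $(\mu_t,q_t)$ with a small multiple of the stationary pair, which does not increase $a_t$, and pass to the limit at the end.

Let $f_n$ be the density of $\mu_{t,\Lambda_n}$ with respect to $\nu_\alpha$, and let $H_n$ be its entropy. Then
\[
\frac{dH_n}{dt}=\sum_b\sum_\eta q_t(\eta,b)\,y,\qquad y=\nabla_b\log f_n .
\]
Bonds which do not meet $\Lambda_n$ contribute nothing. If $b^+\subset\Lambda_n$, take $z=y/2$ in \eqref{young}. The contribution of $b$ is then at most $2\sum_\eta\Psi-\Dir_b(\mu_{t,\Lambda_n})$.

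Call the remaining bonds boundary bonds. For such a bond, let $f$ be the density of the marginal on $\Lambda_n\cup b^+$. Let $d_b$ be the value of $\Dir_b$ at this marginal, and let $k_b=\int f\log(f/f_n)\,d\nu_\alpha$. Note that $f\le Cf_n$. Taking $z=y/L$, the contribution of $b$ is at most $L\sum_\eta\Psi+T_b$, where, with $f^b(\eta)=f(\eta^b)$,
\[
T_b=L\int c_bf\,(e^{y/L}-1)\,d\nu_\alpha=L\int_{y>0}c_b\,(e^{y/L}-1)\big(f-e^{-y/L}f^b\big)\,d\nu_\alpha .
\]
Where the last factor is positive we have $f^b\le e^{y/L}f$, so that
\[
L(e^{y/L}-1)\big(f-e^{-y/L}f^b\big)\le2ye^{y/L}\sqrt f\,\big|\nabla_b\sqrt f\big|+L^{-1}y^2e^{2y/L}f .
\]
For $y>0$ and $L\ge4$,
\[
ye^{y/L}\sqrt f\le Cye^{-y/4}\sqrt{f_n^b}\le C(1-e^{-y/2})\sqrt{f_n^b}=C\big|\nabla_b\sqrt{f_n}\big| .
\]
Since $\int(\sqrt f-\sqrt{f_n})^2d\nu_\alpha\le k_b$, we also have $\int c_b(\nabla_b\sqrt{f_n})^2d\nu_\alpha\le C(d_b+k_b)$. Therefore, for $\iota\in(0,1)$ and $L\ge C/\iota$,
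\[
T_b\le C\big(d_b+\sqrt{d_bk_b}+k_b/L\big)\le\iota Ld_b+\frac C{\iota L}k_b .
\]

We now sum over $n$ with the weights $w_n=L^{-1}e^{-n/L}$. Put $\mathcal E=\sum_nw_n\Dir(\mu_{t,\Lambda_n})$. A bond $b$ is a boundary bond only for the at most $2r$ values of $n$ preceding the first $n_b$ with $b^+\subset\Lambda_{n_b}$. For these values, $Lw_n\le C\sum_{n'\ge n_b}w_{n'}$ and $d_b\le\Dir_b(\mu_{t,\Lambda_{n'}})$ for all $n'\ge n_b$. So the terms $\iota Ld_b$ add up to at most $C\iota\mathcal E$, and the terms $\Psi$ to at most $Ca_t$.

For fixed $n$, the sets $b^+\setminus\Lambda_n$ split into boundedly many families of disjoint subsets of $\Lambda_{n+2r}$. Conditional entropy relative to a product measure is superadditive, so $\sum_bk_b\le C(H_{n+2r}-H_n)$. Finally $\sum_nw_n(H_{n+2r}-H_n)\le C\cH_L/L$. Fixing a small $\iota$, we obtain
\[
\frac d{dt}\cH_L+\frac12\mathcal E\le\frac C{L^2}\cH_L+Ca_t .
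\]
Since $\Dir(\mu_{t,\Lambda_{2L}})\le C\mathcal E$, Gronwall's inequality ends the proof. \qed

\section{Replacement Lemma}\label{repl}

In this section we prove Lemmas \ref{lsi} and \ref{replacement} and the properties of $D$. Here $I$ is any compact interval in $(\rho_*,1)$, and we fix $\rho_-$ with $\rho_*<\rho_-<\min I$. All that we need from the constraints is the following statement, whose proof is postponed to section \ref{paths}.

\begin{proposition}\label{exchange}
There are a linear form $\hgt$, called the \textbf{height}, with $|\hgt z|\le|z|$, increasing integers $R_k\le e^{C(k+1)^4}$, and increasing events $A_k$, $k\ge0$, with the following properties.
\begin{enumerate}
\item[(i)] $A_k$ depends only on the sites of $\Lambda_{R_k}$ of height larger than $3$, and $\nu_\rho(A_k^c)\le p_k:=e^{-2^k}$ for $\rho\ge\rho_-$.
\item[(ii)] Let $y\in\Lambda_1$. To each configuration of $\Lambda_{R_k}$ in $A_k$ one can attach a legal sequence in $\Lambda_{R_k}$, of length at most $R_k$ and product $(0\,y)$, so that no configuration is visited by more than $R_k$ of these sequences.
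\end{enumerate}
\end{proposition}

We write $A_k(z)$ for the translate of $A_k$ centered at $z$. By Schwarz inequality,
\begin{equation}\label{onebond}
\int_{A_k}(\nabla_{0,y}g)^2d\nu_\alpha\le CR_k^3\sum_{b\subset\Lambda_{R_k}}\int c_b(\nabla_bg)^2d\nu_\alpha .
\end{equation}
We shall repeatedly use the factorization, for distinct sites $z_0,\dots,z_m$,
\begin{equation}\label{chain}
(z_0\,z_m)=(z_0\,z_1)(z_1\,z_2)\cdots(z_{m-1}\,z_m)\cdots(z_1\,z_2)(z_0\,z_1).
\end{equation}
When a factor $(z_i\,z_{i+1})$ is applied, the configuration differs from the initial one only at $z_0,\dots,z_{i+1}$ and at $z_m$.

\subsection{Flows and regular sites}
A \textbf{local flow} is a family $J=(J_b)$ of local functions, all but finitely many zero, with $J_b(\eta^b)=-J_b(\eta)$. Put
\[
\dv J=\sum_bc_bJ_b,\qquad\bar J_i=\sum_x\tau_{-x}J_{\{x,x+e_i\}},\quad1\le i\le d .
\]
As in \cite{S3}, paths give rise to flows. Let $A_k'=A_k\setminus\bigcup_{i<k}A_i$. From each $\eta\in A_k'$ with $\eta(0)=1$ and $\eta(e_j)=0$, follow the sequence of Proposition \ref{exchange} to $\eta^{0,e_j}$. Define $J^{j,k}$ by letting $c_bJ_b^{j,k}(\xi)$ be the net number of steps from $\xi$ to $\xi^b$, with $J_b^{j,k}=0$ where $c_b=0$. Then $|J_b^{j,k}|\le CR_k^2$, and the visited configurations have measure at most $(R_k+1)\nu_\rho(A_k')$. Hence, for $\rho\ge\rho_-$,
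\begin{equation}\label{flows}
\dv J^{j,k}=\big(\eta(0)-\eta(e_j)\big)1_{A_k'},\qquad E_{\nu_\rho}|\bar J^{j,k}|^2\le C8^{-k}.
\end{equation}

Let $k_\ell=\lfloor(\log\ell)^{1/5}\rfloor$, so that $R_{k_\ell}=\ell^{o(1)}$. Consider the list of functions $1_{A_k^c}$ and $|\bar J^{j,k}|^2$ for $k\le k_\ell$, and $\prod_{x\in S}\eta(x)$ for $S\subset\Lambda_{\log\ell}$. The origin is \textbf{regular} if $\eta^\ell(0)\ge\rho_-$, if $\eta$ belongs to $A_{k_\ell}$ even after any one site is emptied, and if
\begin{equation}\label{lln}
\Big|\frac1\ell\sum_{i=0}^{\ell-1}\tau_{ie_j}\psi-E_{\nu_{\eta^\ell(0)}}[\psi]\Big|\le\ell^{-1/4}
\end{equation}
for every $j$ and every $\psi$ in the list. Other sites are treated by translation. The functions in the list have range and sup norm $\ell^{o(1)}$, and $2^{k_\ell}$ exceeds every power of $\log\ell$. So \eqref{rare} follows from Proposition \ref{exchange} and Hoeffding's inequality.

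\subsection{Long jumps}
Let $B$ be a box with sides in $[L,2L]$, where $L\ge\ell$. Let $\mathcal G$ be the event that all sites of $B$ are regular. We write $\sum'$ for the sum over pairs $x,y\in B$ on a common coordinate line. Changing one coordinate at a time gives, for every $g$,
\begin{equation}\label{lines}
\frac1{|B|}\sum_{x,y\in B}\int(\nabla_{x,y}g)^2d\nu_\alpha\le\frac CL\sideset{}{'}\sum\int(\nabla_{x,y}g)^2d\nu_\alpha .
\end{equation}

\begin{lemma}\label{moving}
For every $g$,
\[
\sideset{}{'}\sum\int_{\mathcal G}(\nabla_{x,y}g)^2d\nu_\alpha\le CL^3\sum_{b^+\subset B^+}\int c_b(\nabla_bg)^2d\nu_\alpha .
\]
\end{lemma}

\begin{proof}
Assume that $\hgt x\le\hgt y$, and apply \eqref{chain} to the consecutive sites $x=z_0,\dots,z_m=y$. For $\eta\in\mathcal G$, let $k(i)\le k_\ell$ be the least $k$ such that $\eta$, with $y$ emptied, lies in $A_k(z_i)$. This event does not depend on $z_0,\dots,z_{i+1}$, which are too low. So it holds whenever $(z_i\,z_{i+1})$ is applied.

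Put $\lambda_k=2^kR_k^{d+3}$. Emptying $y$ affects at most $R_{k_\ell}+1$ indices $i$. Thus, by \eqref{lln},
\[
\sum_i\lambda_{k(i)}\le CL\Big(\lambda_0+\sum_{k<k_\ell}\lambda_{k+1}\big(p_k+\ell^{-1/4}\big)\Big)+\ell^{o(1)}\le CL .
\]
Use Schwarz inequality with the weights $\lambda_{k(i)}$, change variables, and apply \eqref{onebond}. This gives
\[
\int_{\mathcal G}(\nabla_{x,y}g)^2d\nu_\alpha\le CL\sum_i\sum_{k\le k_\ell}2^{-k}R_k^{-d}\sum_{b\subset z_i+\Lambda_{R_k}}\int c_b(\nabla_bg)^2d\nu_\alpha .
\]
Each site lies between at most $CL^2$ pairs $x,y$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lsi}]
Decompose the entropy according to the numbers of particles in the boxes. The binomial law satisfies $-\log\nu_{\alpha_B}(\bar\eta(B)=s)\le C|B|(s-\alpha_B)^2+\log(|B|+1)$. So the entropy of these numbers is bounded by the last sum in the statement.

For the conditional entropy we use the theorem of Lee and Yau \cite{LY}: under the uniform measure on configurations with $m$ particles on $n$ sites,
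\[
\operatorname{Ent}(g^2)\le\frac Cn\,\log\frac{n^2}{m(n-m)}\ \sum_{x,y}E\big[(\nabla_{x,y}g)^2\big].
\]
On regular configurations the logarithm is bounded. By tensorization and convexity, the conditional entropy is at most $C$ times the sum over $B$ of the left hand side of \eqref{lines}, where $g^2$ is the density of $\mu_{\Lambda^+}$ with respect to a homogeneous Bernoulli measure. Since $g$ vanishes off $\mathcal G$, we have $\int(\nabla_{x,y}g)^2\le2\int_{\mathcal G}(\nabla_{x,y}g)^2$. Now apply \eqref{lines} and Lemma \ref{moving}.
\end{proof}

\subsection{Closed forms}
Fix $\alpha\in I$, and write $E=E_{\nu_\alpha}$ and $\chi=\chi(\alpha)$. Let $\mathbb H$ be the Hilbert space of families $\xi=(\xi_1,\dots,\xi_d)$ with $\xi_j(\eta^{0,e_j})=-\xi_j(\eta)$, with inner product $\langle\xi,\xi'\rangle=\sum_jE[c_j\xi_j\xi_j']$. We set $\xi_b=\tau_x\xi_j$ for $b=\{x,x+e_j\}$. The \textbf{exact} and the \textbf{linear} forms are
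\[
(dF)_j=\sum_x\nabla_{0,e_j}\tau_xF,\qquad\mathfrak l^a_j=a_j\big(\eta(0)-\eta(e_j)\big),
\]
for $F$ local and $a\in\R^d$. They are the gradients of the formal sums $\Gamma=\sum_x\tau_xF$ and $\Gamma=\sum_x(a\cdot x)\eta(x)$. For a local flow $J$ we have $\langle\bar J,\xi\rangle=\sum_bE[c_bJ_b\xi_b]$. When $\xi$ is the gradient of such a $\Gamma$, this equals $-2E[\Gamma\dv J]$. So the closure $\mathcal Z$ of $\{\bar J:\dv J=0\}$ is orthogonal to the exact and the linear forms.

\begin{lemma}\label{closed}
If $\xi\in\mathbb H$ is orthogonal to $\mathcal Z$, to the exact forms and to the linear forms, then $\xi=0$.
\end{lemma}

\begin{proof}
Let $\|\xi\|\le1$, let $n$ be large, and take $\ell=\lfloor\sqrt n\rfloor$. We denote by $\mathcal F_S$ the $\sigma$-algebra generated by the sites of $S$.

\smallskip
\emph{Step 1: a potential.} Every closed path of allowed exchanges gives a local flow without divergence. Hence $\xi_b^n=E[\xi_b|\mathcal F_{\Lambda_{5n}}]$ sums to zero along closed allowed paths which use bonds with $b^+\subset\Lambda_{5n}$. So there is a function $\psi$ with $\nabla_b\psi=\xi_b^n$ on $\{c_b>0\}$ for all these bonds.

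Subtract from $\psi$ its conditional median given the number of particles in $\Lambda_{4n}$ and the configuration outside $\Lambda_{4n}$. Truncate the result at $\pm n^{d+2}$, and call it $\varphi$. Then $|\nabla_{x,y}\varphi|\le|\nabla_{x,y}\psi|$ for $x,y\in\Lambda_{4n}$. Apply \eqref{lines} to $\varphi$, using Lemma \ref{moving} for $\psi$ on $\mathcal G$ and \eqref{rare} off $\mathcal G$. For every cube $B\subset\Lambda_{4n}$ of side $L\ge\ell$ we get
\begin{equation}\label{long}
\frac1{|B|}\sum_{x,y\in B}\|\nabla_{x,y}\varphi\|_2^2\le CL^{d+2}.
\end{equation}
Similarly, \eqref{onebond} with $k=k_\ell$ gives $\|\nabla_b\varphi\|_2\le n^{o(1)}$ for $b\subset\Lambda_{4n}$. By the spectral gap of the long range exclusion process \cite{Q}, the left hand side of \eqref{long} for $B=\Lambda_{4n}$ bounds the mean conditional variance of $\varphi$. As $\varphi$ has conditional median zero,
\begin{equation}\label{size}
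\|\varphi\|_2^2\le Cn^{d+2}.
\end{equation}
In particular the truncation acts on an event of vanishing probability. By uniform integrability, $E[c_b(\nabla_b\varphi-\xi_b)^2]\to0$ uniformly over $b\subset\Lambda_{2n}$.

\smallskip
\emph{Step 2: the bulk terms.} Let $\varphi_m=E[\varphi|\mathcal F_{\Lambda_m}]$. Orthogonality to $d\varphi_m$ gives
\begin{equation}\label{test}
\sum_{m=n}^{2n-1}\sum_bE\big[c_b\xi_b\nabla_b\varphi_m\big]=0 .
\end{equation}
For $b\subset\Lambda_m$ we have $\nabla_b\varphi_m=E[\nabla_b\varphi|\mathcal F_{\Lambda_m}]$. If $b$ is at distance at least $\ell$ from $\Lambda_m^c$, its term is $E[c_b\xi_b^2]+o(1)$. The other $O(n^d\ell)$ terms with $b\subset\Lambda_m$ are $n^{o(1)}$ each. So the terms with $b\subset\Lambda_m$ add up to at least $n^{d+1}(\|\xi\|^2-o(1))$. It remains to show that the other terms add up to $o(n^{d+1})$.

\smallskip
\emph{Step 3: the boundary terms.} Let $b=\{x,y\}$ with $x\in\Lambda_m$ and $y\notin\Lambda_m$, so that $m=|x|$. Its term equals $\chi^{-1}E[Y_b\,(\eta(x)-\alpha)\,\varphi]$, where
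\[
Y_b=E\big[c_b\xi_b\,(\eta(y)-\eta(x))\,\big|\,\mathcal F_{\Lambda_m\setminus\{x\}}\big].
\]
The $Y_b$ are bounded in $L^2$, and they are centered because $\xi$ is orthogonal to the linear forms. Approximating $c_j\xi_j(\eta(0)-\eta(e_j))$ by centered local functions, we see that the sum of $Y_b$ over any set of such bonds has $L^2$ norm $o(n^d)$.

Fix a small $\iota>0$ and partition $\Lambda_{2n}$ into boxes $B$ with sides in $[\iota n,2\iota n]$. Translate each $B$ by $\lceil5\iota n\rceil$ along a coordinate axis, to a box $B'$ all of whose points have larger norm than those of $B$. If $x\in B$ and $x'\in B'$, then $Y_b$ depends neither on $\eta(x)$ nor on $\eta(x')$. Hence
\[
\big|E[Y_b\,(\eta(x)-\eta(x'))\,\varphi]\big|\le C\|\nabla_{x,x'}\varphi\|_2 .
\]
By \eqref{long}, replacing $\eta(x)$ by $\bar\eta(B')$ in all the boundary terms costs at most $C\iota n^{d+1}$. After this replacement, by independence and \eqref{size}, the box $B$ contributes at most
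\[
C\,\Big\|\sum_{b:\,x\in B}Y_b\Big\|_2\ \|\bar\eta(B')-\alpha\|_2\ \|\varphi\|_2=o(n^{d+1}).
\]
Thus \eqref{test} gives $\|\xi\|^2\le C\iota$, and $\iota$ is arbitrary.
\end{proof}

\subsection{Proof of Lemma \ref{replacement}}
Let $\xi^a$ be the projection of $\mathfrak l^a$ on the orthogonal complement of the exact forms. By \eqref{GK}, $\langle\xi^a,\mathfrak l^{a'}\rangle=2\chi\,a'\cdot D(\alpha)a$. By \eqref{flows}, the series $\bar J^j=\sum_k\bar J^{j,k}$ converges in $\mathbb H$. Its product with the gradient of $\Gamma$ is $E[(\eta(0)-\eta(e_j))\nabla_{0,e_j}\Gamma]$. So it is orthogonal to the exact forms, and
\begin{equation}\label{pairing}
\langle\bar J^j,\xi^a\rangle=\langle\bar J^j,\mathfrak l^a\rangle=2\chi a_j .
\end{equation}
It follows that $\xi^{e_i}-\sum_jD_{ij}(\alpha)\bar J^j$ is orthogonal to the exact and to the linear forms. By Lemma \ref{closed} it belongs to $\mathcal Z$. Hence there are local functions $F_i$, local flows $Z^i$ without divergence, and an arbitrarily large $k_0$, such that the local forms
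\[
\mathfrak r^i=\mathfrak l^{e_i}+dF_i-\bar Z^i-\sum_jD_{ij}(\alpha)\sum_{k\le k_0}\bar J^{j,k}
\]
are as small as we wish in $\mathbb H$. Let $\|\cdot\|_\rho$ be the norm at density $\rho$, and set $\mathfrak e(\rho)=C_1\big(\sum_i\|\mathfrak r^i\|_\rho^2+2^{-k_0}\big)$, with a large constant $C_1$. This is a polynomial, and we can arrange that $\mathfrak e(\alpha)<\delta^2$.

Let $Y^i=Z^i+\sum_jD_{ij}(\alpha)\sum_{k\le k_\ell}J^{j,k}$. On regular configurations, $\dv Y^i=\sum_jD_{ij}(\alpha)(\eta(0)-\eta(e_j))$. Therefore $V^\phi=\sum_bc_bu_b$ there, where for $b=\{x,x+e_j\}$,
\[
u_b=\phi_j(x)\big(\eta(x)-\eta(x+e_j)\big)+\sum_{z,i}\phi_i(z)\big(\nabla_b\tau_zF_i-\tau_zY^i_{b-z}\big).
\]
The function $u_b$ is odd under the exchange at $b$ and depends only on $\Lambda^+$. So $|E_\mu[c_bu_b]|\le E_\mu[c_bu_b^2]^{1/2}\,\Dir_b(\mu_{\Lambda^+})^{1/2}$.

Replacing $\phi(z)$ by $\phi(x)$ changes $u_b$ by $o(1)$. Schwarz inequality for the terms $k>k_0$ then gives
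\[
\sum_bc_bu_b^2\le C\sum_x|\phi(x)|^2\,\tau_x\Big(\sum_{i,j}c_j(\mathfrak r_j^i)^2+2^{-k_0}\sum_j\sum_{k\le k_\ell}2^k|\bar J^{j,k}|^2\Big)+o(L^d).
\]
Since $L\ge\ell^2$, we may average the bracket along segments of length $\ell$. By \eqref{lln} and \eqref{flows}, the right hand side is at most $\sum_x|\phi(x)|^2\mathfrak e(\eta^\ell(x))+o(L^d)$ on regular configurations. This proves \eqref{rep1}. The same argument with only the flows $\sum_{k\le k_\ell}J^{j,k}$ proves \eqref{rep2}. \qed

\medskip
We finally prove the assertions of Theorem \ref{main} on $D$. By \eqref{pairing}, $|a|\le C\|\xi^a\|$, so $D$ is positive definite. For $\rho\in I$, the form $\mathfrak l^{e_i}+dF_i-\bar Z^i-\sum_jD_{ij}(\alpha)\bar J^j$ has norm at most $C\mathfrak e(\rho)^{1/2}$ at density $\rho$. Its product with the form $\xi^a$ of that density is $2\chi(\rho)\,a\cdot(D(\rho)-D(\alpha))e_i$. Hence $\limsup_{\rho\to\alpha}|D(\rho)-D(\alpha)|\le C\delta$ for every $\delta$, and $D$ is continuous.

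\section{Allowed Paths}\label{paths}

In this section we prove Proposition \ref{exchange} and Theorem \ref{threshold}.

\subsection{Oriented rules}
The first lemma is the analogue of Toom's eroder criterion \cite{T}.

\begin{lemma}\label{toom}
If there is no oriented rule, then $\rho_c=\rho_*=1$.
\end{lemma}

\begin{proof}
Let $P$ be the set of lattice points of the form $\sum_{z\in\Lambda_{2r}}t_zz$ with $0\le t_z\le2$. We claim that, when $P$ is empty, every bond between $P$ and $P^c$ has rate zero. Since $P$ is finite, this proves the lemma.

Suppose that such a bond, with endpoint $x\in P$, has positive rate. Let $Z=\{z\in\Lambda_{2r}:x+z\notin P\}$. The set $Z$ lies in no open half space bounded by a hyperplane through $0$, since otherwise it would give an oriented rule. So $\sum_{z\in Z}\lambda_zz=0$ for some $\lambda_z\ge0$ with maximum one. Every representation of $x$ has $t_z>1$ for all $z\in Z$. But subtracting $\lambda$ gives a representation which violates this.
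\end{proof}

From now on we fix an oriented rule $(e,U)$ and put $\hgt z=u\cdot z$, normalized by $\sum_i|u_i|=1$. There is $\mathbf s\in\{-1,1\}^d$ with $\hgt\mathbf s=1$. For $a\ge1$, the convex set
\[
V(a,n)=\{z\in\R^d:|z|\le a(\hgt z+3n)\}
\]
contains $\Lambda_n$. It is stable under adding any $y$ with $|y|\le a\hgt y$, in particular $\mathbf s$. Fix $a$ such that this inequality holds on $U\cup\{e\}$.

\begin{lemma}\label{erosion}
Let $V=V(a,n)\cap\Z^d$ and $3n\le h_1<h_2$. Let $S$ be a finite set of sites of height larger than $3n$, containing the slab $V\cap\{h_1<\hgt\le h_2\}$. Let $\xi\le\eta$ on $S$, and let $\mathcal R$ be a set of holes of $\xi$ which are pairwise linked in $S$ for $\xi$. Assume that:
\begin{enumerate}
\item[(i)] all holes of $\xi$ in the slab belong to $\mathcal R$;
\item[(ii)] for $z\in V$ with $\hgt z\le h_1$, the half line $z+\mathbb Ne$ meets $\mathcal R$ at a height in $(h_1,h_2-2r]$;
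\item[(iii)] $\eta$ occupies at least $|V\cap\{\hgt\le h_2\}|$ sites of $\mathcal R$ of height larger than $h_2$.
\end{enumerate}
Then any two holes of $\eta$ in $\Lambda_n$ are linked in $S\cup(V\cap\{\hgt\le h_2\})$.
\end{lemma}

\begin{proof}
Treat the holes of $V\cap\{\hgt\le h_2\}$ by decreasing height. A hole in the slab belongs to $\mathcal R$, and we transpose it with one of the particles in (iii). When a lower hole is treated, all higher sites of $V$ up to height $h_2$ are occupied. So the oriented rule lets it travel in the direction $e$ to the site given by (ii), where we transpose it in the same way. Whenever a link is used, the configuration dominates $\xi$ on $S$. At the end all these holes are in $\mathcal R$, hence linked.
\end{proof}

\subsection{Renormalization}
For integers $n\ge3$ and $K\ge4$, let $\mathsf P(n,K,M,p,\rho)$ be the following statement.

\smallskip
{\sl There is an increasing event $A$, depending only on the sites of $\Lambda_{Kn}$ of height larger than $3n$, with $\nu_\rho(A^c)\le p$. For all $x,y\in\Lambda_n$, one can attach to each configuration of $\Lambda_{Kn}$ in $A$ a legal sequence in $\Lambda_{Kn}$, of length at most $M$ and product $(x\,y)$, so that no configuration is visited by more than $M$ of these sequences.}

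\smallskip
To pass to the next scale, we swap the unknown neighborhood of the target with typical material taken from higher up. Each such swap is a fixed permutation of the sites, and for this reason the congestion remains small.

\begin{lemma}\label{renorm}
Let $m\ge2$ be an integer with $\rho'=\rho/(1-1/m)<1$. Then $\mathsf P(n,K,M,p,\rho)$ implies $\mathsf P(n',K',M',p',\rho')$ with
\[
n'=Kn,\qquad K'=100m^2K,\qquad M'=(K'n')^CM,\qquad p'=\big((CKK')^dp\big)^2,
\]
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Let $V=V(K,n')$, and let $h$ be one of the two numbers $3n'$ and $3n'(3m+2)$. Let $V^-$ be the set of lattice points of $V$ of height at most $h$, and $V^+=V\cap\{\hgt\le(3m+1)h\}$. Given integers $j_z\in\{1,\dots,m\}$, the map $\sigma(z)=z+3hj_z\mathbf s$ is an injection of $V^-$ into $V^+\setminus V^-$. Define
\[
\xi=\eta\circ\sigma\ \text{ on }V^-,\qquad\xi=0\ \text{ on }\sigma(V^-),\qquad\xi=\eta\ \text{ elsewhere}.
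\]
Let $A^h$ be the event that $\xi\in A(w)$ for every $w\in n\Z^d$ within distance $n/2$ of $V^+$. There are at most $(CKK')^d$ such $w$. If $\zeta\in V^+$ and $|w-\zeta|\le n/2$, then $A(w)$ depends only on sites $\zeta+y$ with $\hgt y>2n$ and $|y|\le2Kn$, and these belong to $V$. So $A^h$ is increasing and depends only on the sites of $V$ with height in $(h,(3m+2)h]$.

Choose the $j_z$ independently and uniformly, and let $\eta$ have law $\nu_{\rho'}$. The cube $w+\Lambda_{Kn}$ has diameter less than $3h$, so it contains at most one point of each progression $z+3h\Z\mathbf s$. The values of $\xi$ in this cube are therefore independent, with densities at least $\rho'(1-1/m)=\rho$. Hence some deterministic choice of the $j_z$ makes $\nu_{\rho'}((A^h)^c)\le(CKK')^dp$. The events obtained for the two values of $h$ are independent. We let $A'$ be their union, so that $\nu_{\rho'}(A'^c)\le p'$.

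Let $\eta\in A^h$ and $x,y\in\Lambda_{n'}\subset V^-$. Apply the transpositions $(z\ \sigma(z))$, $z\in V^-$, by decreasing height of $z$. Then apply $(\sigma(x)\ \sigma(y))$, and then the first list in reverse order. The product is $(x\,y)$. Each of these transpositions has the form $(z\,z')$ with $z,z'\in V^+$, $\hgt z\le\hgt z'$ and $\xi(z')=0$. When it is applied, the configuration dominates $\xi$ at all sites of $V$ higher than $z$.

Take successive points $\zeta_i$ of the segment $[z,z']\subset V^+$ at distance at most one from each other. Round them to lattice points $z_i$, discard repetitions, and use \eqref{chain}. If $w\in n\Z^d$ is within $n/2$ of $\zeta_i$, then $z_i,z_{i+1}\in w+\Lambda_n$. The event $A(w)$ does not depend on $z_0,\dots,z_{i+1}$, whose heights are at most $\hgt\zeta_i+2$. So it holds whenever $(z_i\,z_{i+1})$ is applied, and we insert the legal sequence of the previous scale.

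All this takes place in $\Lambda_{K'n'}$. We have concatenated at most $C(K'n')^{d+1}$ old sequences. Given $x,y,h$, each one starts from a fixed permutation of $\eta$. Both the length and the congestion are thus at most $M'$.
\end{proof}

Iterate the lemma with $m_k=2^km$, where $m\ge3$. The densities stay below $\rho/(1-2/m)$. We have $\log K_k\le\log K+Ck\log m+Ck^2$, so $\log n_k=O(k^3)$ and $\log M_k=O(k^4)$. The probability bounds $p^{(k)}$ satisfy $2^{-k}\log p^{(k)}\le\log p+C\log(Km)$. Hence there is $C_d$, depending only on $d$, such that
\begin{equation}\label{criterion}
\begin{gathered}
\mathsf P(n,K,M,p,\rho)\text{ with }p\le(Km)^{-C_d}\\
\text{implies the conclusion of Proposition \ref{exchange} for }\rho_-=\rho/(1-2/m),
\end{gathered}
\end{equation}
provided this number is smaller than one.

\subsection{Proof of Proposition \ref{exchange}}
Since $\rho_*<1$, there is an oriented rule. Take $\rho_*<\rho_1<\rho_2<\rho_-$ and $m$ with $\rho_2/(1-2/m)\le\rho_-$. By \eqref{criterion}, it suffices to obtain $\mathsf P(n,K,M,p,\rho_2)$ with $K$ fixed and $p$ arbitrarily small.

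Let $S=\Lambda_{Kn}\cap\{\hgt>3n\}$, $h_1=6n$ and $h_2=8n$. Let $A$ be the event that there exist $\xi$ and $\mathcal R$ as in Lemma \ref{erosion}. It is increasing and depends only on $S$. For $\eta\in A$ and $x,y\in\Lambda_n$, apply that lemma with $x$ and $y$ emptied. This gives the legal sequences, with some finite $M$.

To estimate $\nu_{\rho_2}(A)$, couple $\xi\le\eta$ site by site, with laws $\nu_{\rho_1}$ and $\nu_{\rho_2}$. Let $\mathcal R$ be the set of holes of $\xi$ in $\Lambda_{(K-4)n}\cap\{\hgt>6n\}$. Cover this region by the cubes $w+\Lambda_n$ with $w\in\lfloor n/2\rfloor\Z^d\cap\Lambda_{(K-3)n}$ and $\hgt w>5n$. Their number is bounded in terms of $K$, their centers form a connected set, and $w+\Lambda_{2n}\subset S$. Along the sequence of $n$ given by \eqref{E}, with probability tending to one, the holes of each cube are linked in $S$ and neighboring cubes share a hole. Then $\mathcal R$ is pairwise linked in $S$.

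Condition (i) holds if $K$ is large. Condition (ii) fails with probability at most $Cn^d\rho_1^n$. Condition (iii) holds with probability tending to one if $K$ is large in terms of $\rho_2-\rho_1$, by the law of large numbers. \qed

\subsection{Proof of Theorem \ref{threshold}}

\subsubsection{\textbf{General constraints}}
Proposition \ref{exchange} implies ergodicity at every $\rho>\rho_*$, so $\rho_c\le\rho_*$. In view of Lemma \ref{toom}, it remains to show that an oriented rule implies $\rho_*<1$.

Fix $n\ge3$ and $h_1=3n$. Choose a finite set $\mathcal R$ of sites whose heights exceed $3n+10r$ and differ pairwise by more than $10r$. We put one of them on each half line of Lemma \ref{erosion}(ii), then fix $h_2$, and then add as many sites as (iii) requires. Let $S_n$ be the set of sites of height larger than $3n$ in a very large cube, and let $\xi=1_{S_n\setminus\mathcal R}$.

Two points of $\mathcal R$ which are consecutive in height are linked. Indeed, the upper hole is surrounded by particles, so it can move at nearly constant height to the half line $z+\mathbb Ne$ issued from the lower hole $z$. The oriented rule lets it descend to $z+e$ and be exchanged with $z$. By Lemma \ref{erosion}, if $S_n$ is occupied, any two holes of $\Lambda_n$ are linked in a fixed finite cube.

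Choose $3=n_1<\dots<n_s$, with $s>C_d$, so that the sets $S_{n_i}$ are disjoint. The event that one of them is occupied gives $\mathsf P(3,K,M,C(1-\rho)^s,\rho)$, with $K,M,C$ independent of $\rho$. Take $\rho=1-4/m$ with $m$ large. By \eqref{criterion}, the conclusion of Proposition \ref{exchange} holds for some $\rho_-<1$.

Now let $n=R_k$. With $\nu_{\rho_-}$-probability tending to one, $A_k(z)$ holds for all $z\in\Lambda_n$. Join two holes of $\Lambda_n$, from the lower to the higher, by a rounded segment as in Lemma \ref{renorm}. Then \eqref{chain} shows that they are linked in $\Lambda_{2n}$. So \eqref{E} holds at $\rho_-$.

\subsubsection{\textbf{Dimension one}}
Assume ergodicity at $\rho$, and let $\rho<\rho'<1$. We prove \eqref{E} at $\rho'$. By Lemma \ref{toom}, up to a reflection, an exchange is allowed whenever the next $2r$ sites to its right are occupied. Moving the right hole towards the left one, we see that
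\begin{equation}\label{star}
\text{two consecutive holes are linked if the second is followed by $2r$ particles.}
\end{equation}

Let $\xi$ have law $\nu_\rho$. By ergodicity, almost surely every finite rearrangement of $\xi$ can be reached. We can use only exchanges of a particle with a hole, and these preserve the order of the holes. So any two consecutive holes can be brought into the situation \eqref{star}, and they are linked in some finite interval.

Call a hole $y$ slow if it is not linked to the preceding hole in $[y-m,y+m]$. Let $\xi'$ be obtained by filling the $2r$ sites after each slow hole. For large $m\ge2r$, its density is smaller than $\rho'$. Any two holes $x<y$ of $\xi'$ are linked in $[x-m,y+m]$. To see this, apply \eqref{chain} to the holes of $\xi$ between $x$ and $y$. At each step the configuration dominates $\xi$ and equals $\xi'$ to the right of $z_{i+1}$. We use \eqref{star} if $z_{i+1}$ is slow, and the link of $\xi$ otherwise.

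Take a long piece of a typical $\xi'$ which begins with a hole followed by $2r$ particles. Add $m$ particles on each side, and let $\omega$ be the periodic extension of this word, with period $q$. Its density is smaller than $\rho'$. By the above and \eqref{star}, all holes of $\omega$ in an interval made of whole periods are linked in that interval.

Suppose that $\eta\ge\omega$ on such an interval, with a surplus of at least $3q$ particles. The surplus particles can be moved at will among the holes of $\omega$. Use them to fill the first two periods. Then treat the holes of the preceding period from right to left: move each one to a hole of $\omega$ in the first period, and transpose it with a surplus particle beyond the second period. Now the configuration dominates $\omega$ on one more period.

Repeat this operation. Under $\nu_{\rho'}$ the surplus performs a random walk with positive drift. Starting from a long enough occupied stretch, it stays above $3q$ forever with positive probability. By the ergodic theorem, with probability tending to one, $(n,2n]$ contains such a successful stretch. We sweep from there past $-n$. All holes of $\Lambda_n$ are carried to holes of $\omega$, so they are linked in $\Lambda_{2n}$.

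\subsubsection{\textbf{The Kob--Andersen models}}
By monotonicity, take $k=d$. We use the following result of \cite{TBF} and \cite[Lemma 3.4]{CMRT}, in the form recalled in \cite[Section 3]{BT}. For every $\rho>0$, with $\nu_\rho$-probability tending to one, a legal sequence in $\Lambda_n$ leads to a configuration in which the inner boundary of $\Lambda_n$ is occupied.

It suffices to show that, when the inner boundary of a cube is occupied, every permutation of its interior is the product of a legal sequence. We argue by induction on $d$; for $d=k=1$ there is no constraint. A full horizontal slice can be swapped with the next one by exchanging the vertical bonds at interior positions in lexicographic order. Indeed, the upper endpoint then has $d-1$ occupied neighbors which precede it, and the lower endpoint has $d-1$ occupied neighbors which follow it. So the bottom face can be brought next to any slice. There the constraint holds as soon as that of the model with $k=d-1$ in dimension $d-1$ does. We permute the interior of the slice by induction, and bring the face back. For $d\ge2$, the slices in all directions generate all permutations of the interior. \qed

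\begin{thebibliography}{99}

\bibitem{AL} Avellaneda, M., Lin, F.-H.: Compactness methods in the theory of homogenization. Comm. Pure Appl. Math. 40 (1987), 803--847.

\bibitem{BCSS} Blondel, O., Canc\`es, C., Sasada, M., Simon, M.: Convergence of a degenerate microscopic dynamics to the porous medium equation. arXiv:1802.05912.

\bibitem{BT} Blondel, O., Toninelli, C.: Kinetically constrained lattice gases: tagged particle diffusion. Ann. Inst. H. Poincar\'e Probab. Statist. 54 (2018); arXiv:1701.07663.

\bibitem{CMRT} Cancrini, N., Martinelli, F., Roberto, C., Toninelli, C.: Kinetically constrained lattice gases. Comm. Math. Phys. 297 (2010), 299--344.

\bibitem{F} Fritz, J.: On the diffusive nature of entropy flow in infinite systems: remarks to a paper by Guo--Papanicolau--Varadhan. Comm. Math. Phys. 133 (1990), 331--352.

\bibitem{FGW} Funaki, T., Gu, C., Wang, H.: Quantitative homogenization and hydrodynamic limit of nongradient exclusion process. Comm. Pure Appl. Math. 79 (2026), 1562--1672.

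\bibitem{FUY} Funaki, T., Uchiyama, K., Yau, H.-T.: Hydrodynamic limit for lattice gas reversible under Bernoulli measures. In: Nonlinear Stochastic PDEs, Springer (1996), 1--40.

\bibitem{GGM} Giunti, A., Gu, C., Mourrat, J.-C.: Quantitative homogenization of interacting particle systems. Ann. Probab. 50 (2022); arXiv:2011.06366.

\bibitem{GLT} Gon\c calves, P., Landim, C., Toninelli, C.: Hydrodynamic limit for a particle system with degenerate rates. Ann. Inst. H. Poincar\'e Probab. Statist. 45 (2009), 887--909.

\bibitem{HT} Hartarsky, I., Toninelli, C.: Kinetically Constrained Models. SpringerBriefs in Mathematical Physics 53, Springer (2025); arXiv:2412.13634.

\bibitem{KL} Kipnis, C., Landim, C.: Scaling Limits of Interacting Particle Systems. Springer (1999).

\bibitem{LSU} Lady\v zenskaja, O. A., Solonnikov, V. A., Ural'ceva, N. N.: Linear and Quasilinear Equations of Parabolic Type. Amer. Math. Soc. (1968).

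\bibitem{LY} Lee, T.-Y., Yau, H.-T.: Logarithmic Sobolev inequality for some models of random walks. Ann. Probab. 26 (1998), 1855--1873.

\bibitem{MST} Martinelli, F., Shapira, A., Toninelli, C.: Diffusive scaling of the Kob--Andersen model in $\Z^d$. Ann. Inst. H. Poincar\'e Probab. Statist. 56 (2020); arXiv:1904.11078.

\bibitem{Q} Quastel, J.: Diffusion of color in the simple exclusion process. Comm. Pure Appl. Math. 45 (1992), 623--679.

\bibitem{S1} Shapira, A.: Hydrodynamic limit for the Kob--Andersen model. Ann. Appl. Probab. 33 (2023), 3493--3519.

\bibitem{S2} Shapira, A.: Noncooperative models of kinetically constrained lattice gases. Electron. J. Probab. 29 (2024); arXiv:2301.13559.

\bibitem{S3} Shapira, A.: Universality in dimension 1 of kinetically constrained lattice gases. arXiv:2608.13208.

\bibitem{TBF} Toninelli, C., Biroli, G., Fisher, D. S.: Cooperative behavior of kinetically constrained lattice gas models of glassy dynamics. J. Stat. Phys. 120 (2005), 167--238.

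\bibitem{T} Toom, A. L.: Stable and attractive trajectories in multicomponent systems. In: Multicomponent Random Systems, Dekker (1980), 549--575.

\bibitem{V} Varadhan, S. R. S.: Nonlinear diffusion limit for a system with nearest neighbor interactions II. In: Asymptotic Problems in Probability Theory, Pitman Res. Notes Math. 283 (1993), 75--128.

\end{thebibliography}

\end{document}
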